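\documentclass{amsart}
\usepackage{amssymb}
\title{A large deviation principle for Gaussian band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\AAA}{{\mathcal{A}}}
\newcommand{\BBB}{{\mathcal{B}}}
\newcommand{\FFF}{{\mathcal{F}}}
\newcommand{\GGG}{{\mathcal{G}}}
\newcommand{\KKK}{{\mathcal{K}}}
\newcommand{\NNN}{{\mathcal{N}}}
\newcommand{\PPP}{{\mathcal{P}}}
\newcommand{\HS}{{\mathrm{HS}}}
\DeclareMathOperator{\trace}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator*{\Glim}{\Gamma\text{-}lim}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Assumption}[subsection]{Assumption}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}

\begin{document}
\begin{abstract}
The empirical distribution of eigenvalues of a real or complex Gaussian
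band matrix of size $N$ and bandwidth $W$ is shown to satisfy a full
large deviation principle at speed $NW$. Every regime in which $W$ tends
to infinity is covered, including that of $W$ proportional to $N$. The
proof rests on an exact formula for the joint density of the eigenvalues,
and on a minimum principle which reduces the resulting non-convex matrix
integral to a control problem in free probability. Block band matrices
with a fixed number of large blocks are treated along the way.
\end{abstract}
\maketitle

\section{Introduction}
Random band matrices are as old as the semicircle law, since both appear
in Wigner's paper \cite{wigner}. The typical behavior of their spectrum
on the global scale is well understood. Laws of large numbers may be
found in \cite{BMP} and \cite{Sh}, and central limit theorems in
\cite{guionnet} and in the work of Anderson and Zeitouni \cite{AZ}. The
third of the classical limit theorems, the large deviation principle
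(LDP), was proved for the GOE and GUE by Ben Arous and Guionnet
\cite{BAG}. For Gaussian band matrices Guionnet \cite{guionnet} obtained
an upper bound, and the full principle has remained open.

In this paper we prove it. To describe the results in the simplest case,
take an $N$-by-$N$ matrix from the GOE ($\beta=1$) or the GUE
($\beta=2$), with off-diagonal entries of variance $1/W$, and replace by
zero every entry at distance more than $W$ from the diagonal. We show
first (Theorem~\ref{Theorem:Density}) that the eigenvalues have joint
density proportional to
\begin{equation}\label{eq:intro}
\prod_{i<j}|\lambda_i-\lambda_j|^\beta\,
e^{-\frac{\beta W}{4}\sum_i\lambda_i^2}
\int\prod_{i=1}^N\det\bigl(1+Y(\lambda_i)Y(\lambda_i)^*\bigr)^{-\beta/2}dY .
\end{equation}
Here $dY$ is Lebesgue measure on the space of $W$-by-$W$ matrices of
polynomials whose $(r,c)$ entry has degree at most $(N-r-c)/W$. We then
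show (Theorem~\ref{Theorem:Main}) that if $W\to\infty$ and
$N/W\to\rho\in[1,\infty]$, the empirical distribution of the eigenvalues
satisfies the LDP at speed $\beta NW/2$. The rate function is good and
depends on $\rho$ alone. It is given by a variational formula; we do not
have a closed form.

The proof has two parts. The first is algebraic. It compares a band
matrix with the Householder reduction of a full one, and yields
(\ref{eq:intro}). The second is the evaluation of the integral in
(\ref{eq:intro}) to leading exponential order. When $W$ is proportional
to $N$ this is an integral over several large matrices, with a potential
that is neither convex nor small. Revealing the columns of $Y$ a few at
a time, we approximate it by the value of a control problem. In the large
$N$ limit the controls may use information which is not a function of
the noise, and this is the usual source of a gap between upper and lower
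bounds. We show that here such information is useless, because the
potential is plurisubharmonic and each step of the dynamic programming
preserves that property.

Full LDP's for the spectrum have so far relied mostly on a classical
formula for the joint density, as in \cite{BAG}, on spherical integrals,
as in \cite{GZ}, or on a chain of blocks of bounded size, as for the
tridiagonal matrices of \cite{zhang}, \cite{GM} and \cite{GGKL}. For
general functionals of several Gaussian matrices, Biane, Capitaine and
Guionnet \cite{BCG} obtained upper and lower bounds by stochastic control
in the manner of \cite{BD}. Matching bounds are known for convex
potentials, see Dabrowski \cite{dabrowski} and Jekel \cite{jekel}, and
our use of control is modeled on this line of work. The recent separation
of the two free entropies in \cite{openai}, see also \cite{jekel26},
shows that the upper bound of \cite{BCG} is not sharp in general. On the
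algebraic side, the reduction we use goes back to Trotter \cite{trotter}
and Dumitriu and Edelman \cite{DE}, and in block form to Bloemendal and
Vir\'ag \cite{BV}. The work closest to (\ref{eq:intro}) is that of Rider
and Valk\'o \cite{RV}. They bias the reduced matrix by a positive power
of a Krylov determinant, and compute the joint density for special powers.
We use instead a product of negative powers, chosen to make the variances
equal along the band. Finally, our minimum principle is a noncommutative
relative of those of Kiselman \cite{kiselman} and Loeb \cite{loeb}; see
also \cite{berndtsson}.

The paper is arranged as follows. The matrices and the rate functions are
defined in \S\ref{sec:model}, and the results are stated in
\S\ref{sec:main}. In \S\ref{sec:krylov} we derive the joint density.
The control problem is studied in \S\ref{sec:control}, which involves no
random matrices, and is applied in \S\ref{sec:limit} to the integral over
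$Y$. The LDP is proved for block band matrices in \S\ref{sec:proofI} and
for band matrices in \S\ref{sec:proofII}.

\section{The model}\label{sec:model}

\subsection{Band and staircase matrices}
\subsubsection{Gaussian matrices}
Fix $\beta\in\{1,2\}$ and let $\FF=\RR$ or $\CC$ accordingly. For
$\beta=1$, read ``symmetric'' for ``Hermitian'' and ``orthogonal'' for
``unitary''. A {\em Gaussian matrix of variance $t$} has independent
entries in $\FF$ with density proportional to $e^{-\beta|x|^2/2t}$. A
{\em pattern} is a symmetric set of positions containing the diagonal.
The {\em Hermitian Gaussian matrix} with a given pattern and variance $t$
has density proportional to $\exp(-\beta\trace X^2/4t)$ on the space of
Hermitian matrices over $\FF$ vanishing off the pattern. If that space
has real dimension $\delta$, then by Chebyshev's inequality
\begin{equation}\label{eq:tight}
P(\trace X^2>y)\leq 2^{\delta/2}e^{-\beta y/8t}.
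\end{equation}

\subsubsection{The two families}
For $1\leq W<N$, the {\em band matrix} $X(N,W)$ is the $N$-by-$N$
Hermitian Gaussian matrix with pattern $\{|i-j|\leq W\}$ and variance
$1/W$.

For $1\leq w<\ell$ and $n\geq1$, put $N=\ell n$ and cut $N$-by-$N$
matrices into $n$-by-$n$ blocks. The {\em staircase matrix}
$S(\ell,w,n)$ is the Hermitian Gaussian matrix of variance $1/n$ whose
pattern consists of the blocks $(a,b)$ with $|a-b|\leq w$. For $n=1$ this
is a band pattern, and for $w=1$ it is block tridiagonal. We put
$$s_n=\beta n^2/2,\qquad q=\sum_{c=1}^w(\ell-c).$$

\subsection{Measures}
\subsubsection{}
We write $\tau$ for normalized traces, $\|A\|_p=\tau(|A|^p)^{1/p}$, and
$\|A\|_\HS^2=\trace A^*A$. The empirical distribution of eigenvalues of
$A$ is $L(A)$. Let $\PPP$ be the space of probability measures on $\RR$
with the weak topology, which we metrize by
$$d(\mu,\nu)=\int\bigl|\mu(-\infty,x]-\nu(-\infty,x]\bigr|\frac{dx}{1+x^2}.$$
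The set $\PPP_R$ of measures with second moment at most $R$ is compact.
Let $t\cdot\mu$ be the image of $\mu$ under $x\mapsto tx$. If $A,B$ are
Hermitian of size $N$, and $A'$ is a principal submatrix of $A$ of size
$N'$, then by the Hoffman--Wielandt inequality and interlacing,
\begin{equation}\label{eq:metric}
\begin{gathered}
d(L(A),L(B))\leq\min\bigl(\|A-B\|_2,\ \pi\rank(A-B)/N\bigr),\\
d(L(A),L(A'))\leq\pi(N-N')/N,\qquad d(\mu,t\cdot\mu)\leq|\log t| .
\end{gathered}
\end{equation}

\subsubsection{}
For functions $I_k,I:\PPP\to[0,\infty]$ we write $I=\Glim_k I_k$ if for
every $\mu$,
$$I(\mu)=\lim_{\epsilon\downarrow0}\liminf_k\inf_{d(\nu,\mu)<\epsilon}I_k(\nu)
=\lim_{\epsilon\downarrow0}\limsup_k\inf_{d(\nu,\mu)<\epsilon}I_k(\nu).$$
The largest convex lower semicontinuous minorant of $I$ is denoted
$\conv I$.

\subsection{A control problem}\label{subsec:control}
Fix $\ell$, $w$ and $\kappa>0$.

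\subsubsection{The potential}
Let $\BBB=M_\ell(\CC)$, with matrix units $e_{ab}$. For $x\in\RR$ and
$c=1,\dots,w$ put
$$\Theta_x=\sum_{r=1}^w\ \sum_{t\geq0:\;tw+r\leq\ell}x^te_{r,tw+r},
\qquad \Pi_c=\sum_{a\leq\ell-c}e_{aa}.$$
An {\em algebra} means a von Neumann algebra with a faithful normal
tracial state $\tau$, containing $\BBB$ as a unital subalgebra. An
example is $M_N(\CC)=\BBB\otimes M_n(\CC)$. For a positive element $M$ of
an algebra, and a finite measure $\mu$ with finite second moment, put
$$\Phi_\mu(M)=\ell^2\int\tau\log\bigl(1+\kappa^{-1}\Theta_xM\Theta_x^*\bigr)
\,\mu(dx).$$
We shall use the standard bounds, valid for $A,B\geq0$,
\begin{equation}\label{eq:log}
0\leq\tau\log(1+A)\leq\log(1+\tau(A)),\quad
|\tau\log(1+A)-\tau\log(1+B)|\leq\|A-B\|_1 .
\end{equation}

\subsubsection{Controls}
Given $m\geq1$, let $p_1,\dots,p_{wm}$ be free Poisson elements of rate
$1/(\ell m)$ and jump size $\ell$, free from each other and from $\BBB$.
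Their common law is the limiting spectral law of $GG^*$, where $G$ is an
$N$-by-$b$ Gaussian matrix of variance $1/n$ and $b/n\to1/m$. In
particular $\tau(p_k)=1/m$. Put $c(k)=\lceil k/m\rceil$.

A {\em control} is a sequence $\Sigma_1,\dots,\Sigma_{wm}$ of invertible
elements such that $0\leq\Sigma_k\leq1$ and
$\Sigma_k\in W^*(\BBB,p_1,\dots,p_{k-1})$. With
$h(\Sigma)=\tau(\Sigma-1-\log\Sigma)\geq 0$, its {\em cost} is
\begin{equation}\label{eq:cost}
\frac{\ell}{m}\sum_{k=1}^{wm}h(\Sigma_k)+
\Phi_\mu\Bigl(\sum_{k=1}^{wm}
\Pi_{c(k)}\Sigma_k^{1/2}p_k\Sigma_k^{1/2}\Pi_{c(k)}\Bigr).
\end{equation}
Let $\FFF_\kappa(\mu)$ be the infimum of the cost over all $m$ and all
controls.

\subsubsection{}
For $\mu\in\PPP$ with finite second moment put
$$J_{\ell,w,\kappa}(\mu)=\frac{\ell}{2}\int x^2d\mu
-\ell^2\iint\log|x-y|\,d\mu\,d\mu+\FFF_\kappa(\mu)+q\log\kappa-\frac{3\ell}{4},$$
and put $J_{\ell,w,\kappa}(\mu)=\infty$ otherwise. None of the objects in
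\S\ref{subsec:control} depends on $\beta$.

\section{Assumptions and main theorems}\label{sec:main}
Our first result holds in every size. Let $\mathcal Y$ be the vector
space of matrices $Y(x)$ of polynomials over $\FF$, made of $w\times w$
blocks of size $n$, in which the entries of the block $(r,c)$ have degree
at most $(\ell-r-c)/w$. A negative bound means that the block vanishes.
Let $dY$ be Lebesgue measure on the coefficients.

\begin{Theorem}\label{Theorem:Density}
For every $t>0$, the eigenvalues of the Hermitian Gaussian matrix with
the pattern of $S(\ell,w,n)$ and variance $t$ have joint density
proportional to
$$\prod_{i<j}|\lambda_i-\lambda_j|^\beta\,e^{-\frac{\beta}{4t}\sum_i\lambda_i^2}
\int_{\mathcal Y}\prod_{i=1}^N
\det\bigl(1+Y(\lambda_i)Y(\lambda_i)^*\bigr)^{-\beta/2}\,dY.$$
\end{Theorem}
\noindent The case $n=1$ is (\ref{eq:intro}). Thus the spectrum of a band
matrix is a mixture of invariant ensembles, and for $\beta=2$ a mixture
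of determinantal processes.

\begin{Theorem}\label{Theorem:Staircase}
Fix $1\leq w<\ell$. As $n\to\infty$, the measures $L(S(\ell,w,n))$ satisfy
the LDP in $\PPP$ with speed $s_n$ and good rate function
$$J_{\ell,w}=\Glim_{\kappa\downarrow0}J_{\ell,w,\kappa}.$$
\end{Theorem}

For band matrices we need only the following
\begin{Assumption}\label{ass}
The bandwidth $W=W(N)<N$ tends to infinity, and $N/W\to\rho\in[1,\infty]$.
\end{Assumption}

\begin{Theorem}\label{Theorem:Main}
Under Assumption \ref{ass}, the measures $L(X(N,W))$ satisfy the LDP in
$\PPP$ with speed $\beta NW/2$ and a good rate function $I_\rho$. That
is, for every Borel set $A\subset\PPP$, all limit points of
$$\frac{2}{\beta NW}\log P\bigl(L(X(N,W))\in A\bigr)$$
lie between $-\inf_{A^\circ}I_\rho$ and $-\inf_{\bar A}I_\rho$.
Moreover: (i) If $\rho<\infty$, then with $\ell=\lfloor\rho w\rfloor+1$,
$$I_\rho=\Glim_{w\to\infty}
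\Bigl(\mu\mapsto\frac{1}{\ell w}J_{\ell,w}(\sqrt w\cdot\mu)\Bigr).$$
(ii) We have $I_\infty=\Glim_{\rho\to\infty}\conv I_\rho$, the limit being
taken along the integers.
\end{Theorem}
\noindent The existence of the $\Gamma$-limits is part of the assertion.
Any sequence of bandwidths tending to infinity satisfies Assumption
\ref{ass} along a subsequence. Taking $W=N-1$ shows that $I_1$ is the
rate function of \cite{BAG}, in the present normalization. Gaussian
concentration and (\ref{eq:metric}) give
$I_\rho\geq\frac12d(\cdot,\mu_\rho)^2$, where $\mu_\rho$ is the limit in
the law of large numbers, so $I_\rho$ vanishes only at $\mu_\rho$.

\section{Pivots and Krylov matrices}\label{sec:krylov}
From here to the end of \S\ref{sec:proofI}, $\ell$ and $w$ are fixed and
$S=S(\ell,w,n)$.

\subsection{Definitions}
Let $T$ be independent of $S$, with $\ell\times w$ blocks, where
$T_{ar}=0$ for $a>r$ and the other blocks are independent Gaussian
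matrices of variance $1/n$. The $\ell\times(w+\ell)$ block matrix $[T,S]$
vanishes below its diagonal. We call its diagonal blocks
$Q_1,\dots,Q_\ell$ the {\em pivots}. They are independent square Gaussian
matrices.

For $V$ of size $N\times wn$ and $Z$ Hermitian of size $N$, let
$K=K(V,Z)$ consist of the first $\ell$ block columns of
$[V,ZV,Z^2V,\dots]$. Let $K_j$ consist of the first $j$ of them, and put
$$D=\prod_{c=1}^w\det K_{\ell-c}^*K_{\ell-c},\qquad
\omega_\kappa=\prod_{c=1}^w
\det\bigl(1+\kappa(K_{\ell-c}^*K_{\ell-c})^{-1}\bigr)^{-\beta n/2}\leq1.$$
A function of $(V,Z)$ is {\em invariant} if it is unchanged by
$(V,Z)\mapsto(UV,UZU^*)$ for unitary $U$. Both $D$ and $\omega_\kappa$ are
invariant.

\begin{Lemma}\label{Lemma:Pivots}
The matrix $K(T,S)$ is block upper triangular, with $j^{th}$ diagonal
block $Q_jQ_{j-w}Q_{j-2w}\cdots$. Further,
$D(T,S)=\prod_{j=1}^\ell\det(Q_j^*Q_j)^{\ell-j}$.
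\end{Lemma}
\proof For $j>w$, block column $j$ of $K$ is $S$ times block column
$j-w$, and $Q_j=S_{j,j-w}$. The first claim follows by induction. Hence
the exponent of $\det Q_j^*Q_j$ in $D$ is the number of pairs $(c,t)$
with $1\leq c\leq w$, $t\geq0$ and $j+tw\leq\ell-c$. Since $c+tw$ takes
each positive integer value once, that number is $\ell-j$. \qed

\begin{Lemma}\label{Lemma:Householder}
Let $Z$ be the Hermitian Gaussian matrix with full pattern, and $V$ an
independent $N\times wn$ Gaussian matrix, both of variance $1/n$. Put
$m_n=ED(T,S)^{\beta n/2}$. For every invariant $F\geq0$,
$$EF(T,S)=m_n\,E\bigl[F(V,Z)D(V,Z)^{-\beta n/2}\bigr].$$
Moreover,
\begin{equation}\label{eq:mn}
\lim_{n\to\infty}s_n^{-1}\log m_n=\frac{\ell^2}{2}\log\ell-\frac34\ell(\ell-1).
\end{equation}
\end{Lemma}
\proof We reduce $[V,Z]$ in $\ell$ steps, as in \cite{BV}. At step $j$,
let $g$ be the part of block column $j$ lying in block rows
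$j,\dots,\ell$, and let $O$ be a fresh Haar unitary of size $n$. Choose,
as a function of $g$ and $O$, a unitary $U$ acting only on the blocks
$j,\dots,\ell$ and taking $g$ to the column with top block
$O(g^*g)^{1/2}$ and zeros below. Replace $(V,Z)$ by $(UV,UZU^*)$.

The earlier block columns vanish in the rows on which $U$ acts, so they
do not change. The later block columns of $V$, and the principal
submatrix of $Z$ on the blocks of index greater than $j-w$, are
independent of everything examined so far. Their law is invariant under
$U$, so they remain independent and Gaussian. By induction, $g$ is a
Gaussian matrix with $(\ell-j+1)n$ rows and $n$ columns. By the formula
for the Wishart density, the law of $Q=O(g^*g)^{1/2}$ has density
proportional to $\det(Q^*Q)^{\beta n(\ell-j)/2}$ with respect to that of
a square Gaussian matrix. By Lemma~\ref{Lemma:Pivots}, the reduced pair
therefore has density $D^{\beta n/2}/m_n$ with respect to the law of
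$(T,S)$. This proves the identity.

The determinant $\det Q_j^*Q_j$ is distributed as a product of
independent variables $\chi^2_{\beta i}/\beta n$, $i=1,\dots,n$. Thus
$$m_n=\prod_{k=0}^{\ell-1}\prod_{i=1}^n
\Bigl(\frac{2}{\beta n}\Bigr)^{\beta nk/2}
\frac{\Gamma(\beta(i+nk)/2)}{\Gamma(\beta i/2)}.$$
By Stirling's formula the limit in (\ref{eq:mn}) is
$\sum_{k=0}^{\ell-1}\int_0^1\int_0^k\log(x+y)\,dy\,dx$, which has the
stated value. \qed

\subsection{The auxiliary integral}
Let $H_1,\dots,H_w$ be independent $N$-by-$n$ Gaussian matrices of
variance $1/n$, and define
\begin{equation}\label{eq:fn}
f_n(\mu)=-\frac1{s_n}\log E\exp\bigl(-s_n\Phi_\mu(M)\bigr),\qquad
M=\sum_{c=1}^w\Pi_cH_cH_c^*\Pi_c.
\end{equation}
If $\mu=N^{-1}\sum_i\delta_{\lambda_i}$, and the $v_i\in\FF^N$ are
independent Gaussian vectors of variance $1/n$, then
\begin{equation}\label{eq:v}
e^{-s_n\Phi_\mu(M)}=\prod_i
\det\bigl(1+\kappa^{-1}\Theta_{\lambda_i}M\Theta_{\lambda_i}^*\bigr)^{-\beta/2}
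=E_v\,e^{-\frac{\beta n}{2\kappa}\sum_i
v_i^*\Theta_{\lambda_i}M\Theta_{\lambda_i}^*v_i}.
\end{equation}

\begin{Proposition}\label{Proposition:Exact}
For every measurable $F\geq0$ on $\PPP$,
$$E\bigl[F(L(S))\,\omega_\kappa(T,S)\bigr]=
m_n\kappa^{-qs_n}E\bigl[F(L(Z))\,e^{-s_nf_n(L(Z))}\bigr].$$
\end{Proposition}
\proof Integrating over the $H_c$ gives
$$\omega_\kappa D^{-\beta n/2}=
\prod_c\det(\kappa+K_{\ell-c}^*K_{\ell-c})^{-\beta n/2}
=\kappa^{-qs_n}E_H\exp\Bigl(-\frac{\beta n}{2\kappa}\trace KMK^*\Bigr).$$
We insert this in Lemma~\ref{Lemma:Householder} and condition on $Z$. In
an eigenbasis of $Z$ the matrix $V$ is still Gaussian. Let $v_i^*$ be its
$i^{th}$ row, extended arbitrarily to length $N$. The $i^{th}$ row of $K$
is $v_i^*\Theta_{\lambda_i}$, so that
$\trace KMK^*=\sum_iv_i^*\Theta_{\lambda_i}M\Theta_{\lambda_i}^*v_i$. Now
integrate over $V$ by (\ref{eq:v}). \qed

\subsection{Proof of Theorem \ref{Theorem:Density}}
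The first $w$ block rows of
$\kappa^{-1/2}\Theta_x[\Pi_1H_1,\dots,\Pi_wH_w]$ form an element $Y(x)$ of
$\mathcal Y$, and the other rows vanish. The coefficients of $Y$ are
independent Gaussian variables of variance $1/\kappa n$, and $\mathcal Y$
has real dimension $2qs_n$. Hence
$$\kappa^{-qs_n}e^{-s_nf_n(L(Z))}=\Bigl(\frac{\beta n}{2\pi}\Bigr)^{qs_n}
\int_{\mathcal Y}e^{-\beta n\kappa|Y|^2/2}
\prod_i\det\bigl(1+Y(\lambda_i)Y(\lambda_i)^*\bigr)^{-\beta/2}dY,$$
where $|Y|$ is the Euclidean norm of the coefficients. Let
$\kappa\downarrow0$ in Proposition~\ref{Proposition:Exact}. Monotone
convergence and the joint density of the GOE or GUE give the theorem for
$t=1/n$. The integral over $\mathcal Y$ is homogeneous in $\lambda$, so
the general case follows by scaling. \qed

\section{Weak controls and a minimum principle}\label{sec:control}
Fix $\kappa$, $m$, and a finite measure $\mu$ of compact support.

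\subsection{Weak controls and real controls}
A {\em weak control} consists of elements $p_k,\Sigma_k$ of some algebra,
$1\leq k\leq wm$, such that:
\begin{itemize}
\item $\Sigma_k$ is invertible and $0\leq\Sigma_k\leq1$.
\item $p_k$ has the free Poisson law of \S\ref{subsec:control}, and is free
from the algebra generated by $\BBB$, $p_1,\dots,p_{k-1}$ and
$\Sigma_1,\dots,\Sigma_k$.
\end{itemize}
Its cost is again (\ref{eq:cost}). The algebra
$W^*(\BBB,p_1,\dots,p_{wm})$ has a conjugate-linear automorphism fixing
the $e_{ab}$ and the $p_k$. We call a control {\em real} if this
automorphism fixes every $\Sigma_k$.

Limits of matrix controls are only weak controls, whereas real controls
can be implemented with matrices over either field. So the following is
what makes our bounds match.

\begin{Proposition}\label{Proposition:Control}
For every weak control and every $\epsilon>0$, there is a real control
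whose cost exceeds that of the weak control by at most $\epsilon$.
\end{Proposition}

\subsection{Admissible functionals}
A {\em morphism} of algebras is a normal $*$-homomorphism, linear or
conjugate-linear, which fixes the $e_{ab}$ and preserves the traces of
self-adjoint elements. An {\em admissible functional} $\Psi$ assigns a
number $\Psi(M)\geq0$ to each positive element of each algebra, subject
to the following conditions:
\begin{itemize}
\item $\Psi$ is invariant under morphisms.
\item $|\Psi(M)-\Psi(M')|\leq C\|M-M'\|_1$, with $C$ the same for all
algebras.
\item $z\mapsto\Psi(\sum_iY_i(z)Y_i(z)^*)$ is subharmonic, for every finite
family of holomorphic functions $Y_i$ from an open subset of $\CC$ to an
algebra.
\end{itemize}
The functional $\Phi_\mu$ is admissible. The first condition holds
because $\Theta_x$ is real, and the second by (\ref{eq:log}). The third
holds because, for a holomorphic row vector $Y$,
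$$\partial_z\partial_{\bar z}\,\tau\log(1+YY^*)=
\tau\bigl((1+YY^*)^{-1}Y'(1+Y^*Y)^{-1}Y'^*\bigr)\geq0.$$

\subsection{One step of the problem}
Fix $\gamma\in(0,1)$, one of the projections $\Pi=\Pi_c$, and an
admissible $\Psi$. For an algebra $\AAA$ put
$\KKK(\AAA)=\{\Sigma\in\AAA:\gamma\leq\Sigma\leq1\}$. For $M\geq0$ and
invertible $\Sigma\geq0$ in $\AAA$ put
$$\Omega(M,\Sigma)=\frac{\ell}{m}h(\Sigma)+
\Psi\bigl(M+\Pi\Sigma^{1/2}p\Sigma^{1/2}\Pi\bigr).$$
Here $p$ has the law of the $p_k$, and $\Psi$ is evaluated in the free
product $\AAA*W^*(p)$. Morphisms extend to the free product, so $\Omega$
is invariant under them. It is $\|\cdot\|_1$-Lipschitz in $M$. It is also
$\|\cdot\|_2$-Lipschitz in $\Sigma\in\KKK(\AAA)$, because a Lipschitz
function on $[\gamma,1]$ acts in a Lipschitz way for $\|\cdot\|_2$. The
constants do not depend on $\AAA$.

\begin{Lemma}\label{Lemma:Convex}
(i) If $Y_i(z)$ and $A(z)$ are holomorphic with values in $\AAA$, and
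$A(z)$ is invertible, then $\Omega(\sum_iY_iY_i^*,AA^*)$ is subharmonic.
(ii) For $\Sigma_0,\Sigma_1\in\KKK(\AAA)$ there is
$\Sigma_{1/2}\in\KKK(\AAA)$ with
$$\Omega(M,\Sigma_{1/2})\leq\frac{\Omega(M,\Sigma_0)+\Omega(M,\Sigma_1)}{2}
-\frac{\ell}{8m}\|\Sigma_0-\Sigma_1\|_2^2.$$
\end{Lemma}
\proof (i) Write $A=(AA^*)^{1/2}u$ with $u\in\AAA$ unitary. The element
$upu^*$ has the law of $p$ and is free from $\AAA$. Hence
\begin{equation}\label{eq:gauge}
\Omega(M,AA^*)=\frac{\ell}{m}h(AA^*)+\Psi(M+\Pi ApA^*\Pi).
\end{equation}
The last term is subharmonic, as we see by adding $\Pi A(z)p^{1/2}$ to
the family $Y_i$. So is $\tau(AA^*)$. Finally $\tau\log AA^*$ is
harmonic, since its $z$-derivative $\tau(A^{-1}A')$ is holomorphic.

(ii) Define the self-adjoint element $H$ by
$e^{2H}=\Sigma_0^{-1/2}\Sigma_1\Sigma_0^{-1/2}$, and put
$A(z)=\Sigma_0^{1/2}e^{zH}$. Then $A(z)A(z)^*=:\Sigma_t$ depends only on
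$t=\mathrm{Re}\,z$, and the notation is consistent at $t=0,1$. The
element $\Sigma_{1/2}$ is the geometric mean of $\Sigma_0$ and
$\Sigma_1$. That mean is monotone in both arguments, so
$\Sigma_{1/2}\in\KKK(\AAA)$. The functions $\tau\log AA^*$ and
$\Psi(M+\Pi ApA^*\Pi)$ depend only on $t$. Being harmonic and
subharmonic, they are respectively affine and convex in $t$. For the
remaining term, since $\|A(0)\|,\|A(1)\|\leq1$, we have
$$\tfrac12\tau(\Sigma_0+\Sigma_1)-\tau(\Sigma_{1/2})
=\tfrac12\|A(0)-A(1)\|_2^2\geq\tfrac18\|\Sigma_0-\Sigma_1\|_2^2. \qed$$

\begin{Lemma}[``The minimum principle'']\label{Lemma:Minimum}
For $M\geq0$ in an algebra $\AAA$ put
$$\Psi^\flat(M)=\inf\{\Omega(M,\Sigma):\Sigma\in\KKK(W^*(\BBB,M))\}.$$
(i) We have $\Omega(M,\Sigma)\geq\Psi^\flat(M)$ for all
$\Sigma\in\KKK(\AAA)$. (ii) If a morphism $\iota:\AAA\to\AAA$ with
$\iota^2=\mathrm{id}$ fixes $M$, the infimum may be restricted to those
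$\Sigma$ fixed by $\iota$. (iii) The functional $\Psi^\flat$ is admissible.
\end{Lemma}
\proof Put $\NNN=W^*(\BBB,M)$. Let $\alpha$ be the infimum of
$\Omega(M,\Sigma)$ over all algebras $\AAA'\supset\NNN$ and all
$\Sigma\in\KKK(\AAA')$. Call $\Sigma$ {\em $\epsilon$-optimal} if
$\Omega(M,\Sigma)\leq\alpha+\epsilon$. By Lemma~\ref{Lemma:Convex}(ii), two
$\epsilon$-optimal elements of the same algebra are within
$C\sqrt\epsilon$ of each other in $\|\cdot\|_2$.

(i) Let $\Sigma\in\KKK(\AAA')$ be $\epsilon$-optimal. Its two copies
$\Sigma_0,\Sigma_1$ in the amalgamated free product $\AAA'*_\NNN\AAA'$ are
$\epsilon$-optimal as well. If $E_\NNN$ is the conditional expectation
onto $\NNN$, then
$\|\Sigma_0-\Sigma_1\|_2^2=2\|\Sigma-E_\NNN\Sigma\|_2^2$. Hence
$E_\NNN\Sigma$, which belongs to $\KKK(\NNN)$, is
$(\epsilon+C\sqrt\epsilon)$-optimal. Thus $\alpha=\Psi^\flat(M)$.

(ii) If $\Sigma\in\KKK(\NNN)$ is $\epsilon$-optimal, so is
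$\iota\Sigma\in\KKK(\NNN)$. Their average is then
$(\epsilon+C\sqrt\epsilon)$-optimal.

(iii) Invariance is clear from the definition. By (i), on a given algebra
$\AAA$ the functional $\Psi^\flat$ is the infimum over $\KKK(\AAA)$ of
uniformly Lipschitz functions of $M$, so it is Lipschitz. It remains to
prove the sub-mean inequality for $M(z)=\sum_iY_i(z)Y_i(z)^*$, and we may
take the disc in question to be the closed unit disc. By continuity there
is a step function $\Sigma(\zeta)$ on the unit circle $\mathbb T$, with
values in $\KKK(\AAA)$, such that
$\Omega(M(\zeta),\Sigma(\zeta))\leq\Psi^\flat(M(\zeta))+\epsilon$.

We now use Arveson's factorization theorem
\cite[Theorem 4.2.1]{arveson}, see also \cite[\S8]{PX}. It states that a
positive invertible element $\Sigma$ of
$L^\infty(\mathbb T)\bar\otimes\AAA$ can be written $AA^*$, where $A$ and
$A^{-1}$ are bounded and have no Fourier coefficients of negative index.
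The Poisson extension $A(z)$ is holomorphic and invertible in the open
disc, with $\|A(z)\|\leq1$ and $\|A(z)^{-1}\|\leq\gamma^{-1/2}$. Hence
$\Sigma^\circ(z):=A(z)A(z)^*\in\KKK(\AAA)$. As $r\uparrow1$, we have
$\Sigma^\circ(r\,\cdot)\to\Sigma$ in $L^2(\mathbb T;L^2(\AAA))$. By (i)
and Lemma~\ref{Lemma:Convex}(i), with $d\zeta$ the uniform probability
measure,
$$\Psi^\flat(M(0))\leq\Omega(M(0),\Sigma^\circ(0))\leq
\lim_{r\uparrow1}\int\Omega(M(r\zeta),\Sigma^\circ(r\zeta))\,d\zeta
\leq\int\Psi^\flat(M(\zeta))\,d\zeta+\epsilon. \qed$$

\subsection{Proof of Proposition \ref{Proposition:Control}}
Choose $\gamma$ so that the given weak control has $\Sigma_k\geq\gamma$
for all $k$. Put $\Psi_{wm}=\Phi_\mu$ and $\Psi_{k-1}=\Psi_k^\flat$, using
$\Pi=\Pi_{c(k)}$ at step $k$. All the $\Psi_k$ are admissible by
Lemma~\ref{Lemma:Minimum}(iii). Let $M_k$ be the sum of the first $k$
terms in the argument of $\Phi_\mu$ in (\ref{eq:cost}). Since $p_k$ is
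free from $W^*(\BBB,M_{k-1},\Sigma_k)$, Lemma~\ref{Lemma:Minimum}(i) gives
$$\Psi_{k-1}(M_{k-1})\leq\frac{\ell}{m}h(\Sigma_k)+\Psi_k(M_k).$$
Summing, the cost of the weak control is at least $\Psi_0(0)$. On the
other hand, Lemma~\ref{Lemma:Minimum}(ii) lets us choose successively
$\Sigma_k\in\KKK(W^*(\BBB,M_{k-1}))$, fixed by the conjugation, for which
this inequality is an equality up to $\epsilon/wm$. We obtain a real
control of cost at most $\Psi_0(0)+\epsilon$. \qed

\section{The limiting free energy}\label{sec:limit}
We fix $\kappa$ and evaluate (\ref{eq:fn}).

\begin{Proposition}\label{Proposition:FreeEnergy}
For each $R$, the function $\FFF_\kappa$ is continuous on $\PPP_R$, and
$f_n(\mu)-\FFF_\kappa(\mu)\to0$ uniformly over the empirical measures
$\mu\in\PPP_R$ of $N$ points.
\end{Proposition}

We use asymptotic freeness in the following form, see \cite{voiculescu}
and \cite{CS}. If $G$ is an $N$-by-$b$ Gaussian matrix of variance $1/n$
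and $b/n\to1/m$, then $GG^*$ is bounded in norm with probability tending
to one. It converges in law to $p$, and it is asymptotically free, in
probability, from any independent family of matrices of bounded norm.

\subsection{The Gibbs measure}\label{subsec:gibbs}
\subsubsection{Batches}
Given $m\leq n$, divide the columns of each $H_c$ into $m$ batches of
nearly equal size. We obtain independent Gaussian matrices
$G_1,\dots,G_{wm}$, where $G_k$ has $b_k\leq2n/m$ columns and
$b_k/n\to1/m$. Let $P_0$ be their joint law. For a sequence $Y=(Y_k)$ of
matrices of the same shapes put $M(Y)=\sum_k\Pi_{c(k)}Y_kY_k^*\Pi_{c(k)}$.
With $\mathrm{Ent}$ denoting relative entropy, the Gibbs variational
principle reads
\begin{equation}\label{eq:gibbs}
f_n(\mu)=\min_\nu\Bigl(E_\nu\Phi_\mu(M(Y))+s_n^{-1}\mathrm{Ent}(\nu|P_0)\Bigr).
\end{equation}
The minimizer is the Gibbs measure, with density proportional to
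$e^{-s_n\Phi_\mu(M(Y))}$.

If the columns of $Y_k$ are independent centered Gaussian vectors of
covariance $\Sigma/n$, the entropy of $Y_k$ relative to $G_k$ is
\begin{equation}\label{eq:entropy}
s_n\,\frac{\ell b_k}{n}\,h(\Sigma).
\end{equation}
Any other law with $EY_kY_k^*=b_k\Sigma/n$ has at least this relative
entropy, because the logarithm of the ratio of the two Gaussian densities
is an affine function of $Y_kY_k^*$.

\subsubsection{A mixture of Gaussians}
Let $\mu=N^{-1}\sum_i\delta_{\lambda_i}$, with at most $N$ terms. By
(\ref{eq:v}), the Gibbs measure is the $Y$-marginal of the product
Gaussian law of $(Y,v)$ tilted by
$$\exp\Bigl(-\frac{\beta n}{2}\trace BM(Y)\Bigr),\qquad
B=\kappa^{-1}\sum_i\Theta_{\lambda_i}^*v_iv_i^*\Theta_{\lambda_i}.$$
Under this joint law:
\begin{itemize}
\item Given $v$, all the columns of $Y$ are independent centered Gaussian
vectors. Those of $Y_k$ have covariance $C_{c(k)}/n$, where
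$C_c=(1+\Pi_cB\Pi_c)^{-1}\leq1$.
\item Given $Y$, the $v_i$ are centered Gaussian vectors with covariance
at most $1/n$.
\end{itemize}
In particular $E\tau(M(Y))\leq N^{-1}E\|Y\|_\HS^2\leq w$.

\subsection{Reduction to bounded support}
The argument $M$ of $\Phi_\mu$ in (\ref{eq:cost}) satisfies
$\tau(M)\leq w$. By (\ref{eq:log}), for $\tau(M)$ bounded the integrands
in $\Phi_\mu(M)$ are equicontinuous in $x$ on compact sets, and are
$O(\log(2+x^2))$. Thus $\FFF_\kappa$ is continuous on $\PPP_R$.

Let $\mu^u$ be the restriction of $\mu\in\PPP_R$ to $[-u,u]$. By
(\ref{eq:log}) and Jensen's inequality, every random $M\geq0$ with
$E\tau(M)\leq w$ satisfies
$$0\leq E\bigl[\Phi_\mu(M)-\Phi_{\mu^u}(M)\bigr]\leq\epsilon(u),$$
where $\epsilon(u)\to0$ as $u\to\infty$, uniformly in $\mu\in\PPP_R$.
Hence $0\leq\FFF_\kappa(\mu)-\FFF_\kappa(\mu^u)\leq\epsilon(u)$. Using the
Gibbs measure of $\mu^u$ as a trial measure in (\ref{eq:gibbs}), we also
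get $0\leq f_n(\mu)-f_n(\mu^u)\leq\epsilon(u)$ for empirical $\mu$.

Since $\PPP_R$ is compact, it is now enough to prove the following. Let
$\mu_n=N^{-1}\sum_i\delta_{\lambda_i}$ have at most $N$ terms, all with
$|\lambda_i|\leq u$, and let $\mu_n$ converge weakly to $\mu$ along some
sequence of $n$. Then $f_n(\mu_n)\to\FFF_\kappa(\mu)$ along that sequence.

\subsection{The upper bound}
By Proposition~\ref{Proposition:Control}, there is a real control with
cost as close as we please to $\FFF_\kappa(\mu)$. Say that
$\gamma\leq\Sigma_k\leq1$, and put $\chi(x)=\min(1,\max(\gamma,x))$. Each
$\Sigma_k$ is a $\|\cdot\|_2$-limit of self-adjoint polynomials with real
coefficients in the $e_{ab}$ and $p_1,\dots,p_{k-1}$. The function $\chi$
acts as a $\|\cdot\|_2$-contraction, and the cost is
$\|\cdot\|_2$-continuous. So we may assume that $\Sigma_k=\chi(\pi_k)$ for
such a polynomial $\pi_k$.

Let $\Sigma_k^{(n)}$ be obtained by substituting $G_jG_j^*$ for $p_j$. It
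is a matrix over $\FF$. Let $\nu$ be the law of the matrices
$Y_k=(\Sigma_k^{(n)})^{1/2}G_k$. The map from $G$ to $Y$ is triangular
and invertible. Hence, given $Y_1,\dots,Y_{k-1}$, the columns of $Y_k$ are
independent Gaussian vectors of covariance $\Sigma_k^{(n)}/n$. By
(\ref{eq:gibbs}), (\ref{eq:entropy}) and the chain rule for entropy,
$$f_n(\mu_n)\leq E\Bigl[\sum_k\frac{\ell b_k}{n}h(\Sigma_k^{(n)})
+\Phi_{\mu_n}(M(Y))\Bigr].$$
The quantity in brackets is bounded in $L^2$. By asymptotic freeness it
converges in probability to the cost of the control. Therefore
$\limsup f_n(\mu_n)\leq\FFF_\kappa(\mu)$.

\subsection{The lower bound}
Fix $m$ and let $(Y,v)$ have the joint law of \S\ref{subsec:gibbs}, for
the measure $\mu_n$. We show that each batch is nearly Gaussian given the
earlier ones. As in the pinning lemma of \cite{montanari}, the reason is
that most increments of a bounded martingale are small.

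\subsubsection{Conditional covariances}
Let $\GGG_k$ be the $\sigma$-field generated by $Y_1,\dots,Y_k$, and put
$$\Sigma_k=E(C_{c(k)}|\GGG_{k-1}),\qquad\Sigma_k'=E(C_{c(k)}|\GGG_k).$$
We have $E(B|Y)\leq\ell\kappa^{-1}\max_{|x|\leq u}\|\Theta_x\|^2$. By
operator convexity of the inverse, $\gamma\leq\Sigma_k\leq1$ for some
$\gamma>0$ independent of $n$ and $m$. For each $c$, the differences
$\Sigma_k'-\Sigma_k$ with $c(k)=c$ are increments of a martingale of
norm at most one. Hence
\begin{equation}\label{eq:martingale}
\sum_kE\|\Sigma_k'-\Sigma_k\|_2^2\leq w.
\end{equation}
Also $E(Y_kY_k^*|\GGG_{k-1})=b_k\Sigma_k/n$. By (\ref{eq:gibbs}), the
chain rule, and the remark after (\ref{eq:entropy}),
\begin{equation}\label{eq:lower}
f_n(\mu_n)\geq E\Bigl[\sum_k\frac{\ell b_k}{n}h(\Sigma_k)
+\Phi_{\mu_n}(M(Y))\Bigr].
\end{equation}

\subsubsection{Coupling with Gaussian batches}
We use \cite[Proposition 3.1]{LNP}. Suppose that a centered random vector
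$\xi$ in Euclidean space satisfies
$E\,\xi\cdot\nabla\varphi(\xi)=E\trace(\mathsf T(\xi)\nabla^2\varphi(\xi))$
for all smooth test functions $\varphi$. Then $\xi$ can be coupled with a
standard Gaussian vector $g$ so that
$E|\xi-g|^2\leq E\|\mathsf T(\xi)-1\|_\HS^2$.

Condition on $\GGG_{k-1}$ and take
$\xi=\sqrt{\beta n}\,\Sigma_k^{-1/2}Y_k$, viewed as a real vector. Given
$v$ as well, $\xi$ is Gaussian. Integration by parts shows that the
hypothesis holds with $\mathsf T$ acting on each column by
$\Sigma_k^{-1/2}\Sigma_k'\Sigma_k^{-1/2}$. Thus
$\|\mathsf T-1\|_\HS^2\leq\beta b_kN\gamma^{-2}\|\Sigma_k'-\Sigma_k\|_2^2$.
So, given $\GGG_{k-1}$, we can couple $Y_k$ with a Gaussian matrix $G_k$
of variance $1/n$ in such a way that $\tilde Y_k=\Sigma_k^{1/2}G_k$
satisfies
$$N^{-1}E\|Y_k-\tilde Y_k\|_\HS^2\leq
\frac{2}{m\gamma^2}E\|\Sigma_k'-\Sigma_k\|_2^2.$$
Choose these couplings measurably. Given $Y$, sample the $G_k$
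independently from the corresponding kernels, the $k^{th}$ of which
depends only on $Y_1,\dots,Y_k$. Then $G_k$ is independent of
$(Y_j,G_j)_{j<k}$, and hence of
$(G_1,\dots,G_{k-1},\Sigma_1,\dots,\Sigma_k)$. By (\ref{eq:martingale})
and the Cauchy--Schwarz inequality,
$$E\|M(Y)-M(\tilde Y)\|_1\leq
N^{-1}E\bigl[\|Y-\tilde Y\|_\HS(\|Y\|_\HS+\|\tilde Y\|_\HS)\bigr]
\leq\frac{3w}{\gamma\sqrt m}.$$
So we may replace $Y$ by $\tilde Y$ in (\ref{eq:lower}) at the price of an
error $C/\sqrt m$, with $C$ independent of $n$ and $m$.

\subsubsection{Passage to the limit}
Let $\mathcal C_n\geq0$ be the quantity in brackets in (\ref{eq:lower}),
with $\tilde Y$ in place of $Y$. By asymptotic freeness and a diagonal
argument, there are events of probability tending to one such that, along
any sequence of outcomes chosen from them, the following hold. The
matrices $G_kG_k^*$ are bounded in norm and converge in law to $p$.
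Further, $G_kG_k^*$ is asymptotically free from the family consisting of
$\BBB$, the $G_jG_j^*$ with $j<k$, and the $\Sigma_j$ with $j\leq k$.

Since $\mathcal C_n\geq0$, we can choose these outcomes so that
$\mathcal C_n\leq(1+o(1))E\mathcal C_n$. Take a tracial ultraproduct of
the algebras $M_N(\CC)$ along a subsequence realizing
$\liminf f_n(\mu_n)$. The chosen matrices define a weak control there,
and its cost for $\mu$ is the limit of $\mathcal C_n$. By
Proposition~\ref{Proposition:Control} this cost is at least
$\FFF_\kappa(\mu)$. Hence
$$\liminf f_n(\mu_n)\geq\FFF_\kappa(\mu)-C/\sqrt m.$$
Letting $m\to\infty$ proves Proposition~\ref{Proposition:FreeEnergy}. \qed

\section{Proof of Theorem \ref{Theorem:Staircase}}\label{sec:proofI}
We begin with an approximation lemma which will be used three times.

\begin{Lemma}\label{Lemma:Approx}
Let $L_n$ be random elements of $\PPP$, exponentially tight at speed
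$a_n\to\infty$, and put $\Lambda_n(F)=a_n^{-1}\log Ee^{a_nF(L_n)}$.
Suppose that functions $I_k\geq0$ satisfy
$$\lim_{k\to\infty}\limsup_{n\to\infty}
\bigl|\Lambda_n(F)-\sup(F-I_k)\bigr|=0$$
for every bounded Lipschitz $F$. Then $I=\Glim I_k$ exists, and $L_n$
satisfies the LDP with speed $a_n$ and good rate function $I$.
\end{Lemma}
\proof The hypothesis implies that $\Lambda_n(F)$ and $\sup(F-I_k)$
converge to the same limit $\Lambda(F)$. Bounded Lipschitz functions form
a well-separating class. By Bryc's theorem \cite[Theorem 4.4.10]{DZ} the
LDP holds with some good rate function $I$, and $\Lambda(F)=\sup(F-I)$ by
Varadhan's lemma. Take $F=-b\min(1,d(\cdot,\mu)/\epsilon)$. For any
function $I'\geq0$ and any $\epsilon'>0$,
$$\min\Bigl(b,\inf_{d(\nu,\mu)<\epsilon}I'(\nu)\Bigr)\leq-\sup(F-I')\leq
\inf_{d(\nu,\mu)<\epsilon'}I'(\nu)+b\epsilon'/\epsilon.$$
Apply this to $I_k$ and to $I$. Let $k\to\infty$, $\epsilon'\to0$,
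$b\to\infty$ and $\epsilon\to0$, in that order. Since $I$ is lower
semicontinuous, we get $I=\Glim I_k$. \qed

\begin{Lemma}\label{Lemma:Weighted}
For every $\kappa>0$ and every bounded continuous $F$,
$$\lim_{n\to\infty}s_n^{-1}\log E\bigl[e^{s_nF(L(S))}\omega_\kappa(T,S)\bigr]
=\sup(F-J_{\ell,w,\kappa}).$$
In particular $J_{\ell,w,\kappa}\geq0$.
\end{Lemma}
\proof By \cite{BAG}, the measures $L(Z)$ satisfy the LDP at speed $s_n$
with good rate function
$$J^0(\mu)=\frac\ell2\int x^2d\mu-\ell^2\iint\log|x-y|\,d\mu\,d\mu
+\frac{\ell^2}2\log\ell-\frac34\ell^2.$$
By Proposition~\ref{Proposition:Exact} and (\ref{eq:mn}), we have to show
that $s_n^{-1}\log Ee^{s_n(F-f_n)(L(Z))}$ tends to
$\sup(F-\FFF_\kappa-J^0)$. By (\ref{eq:tight}), the event
$L(Z)\notin\PPP_R$ has exponential cost tending to infinity with $R$.

For the upper bound we may discard that event, since $f_n\geq0$. On the
compact set $\PPP_R$ we replace $f_n$ by the continuous function
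$\FFF_\kappa$, using Proposition~\ref{Proposition:FreeEnergy}, and apply
Varadhan's upper bound. For the lower bound, fix $\mu$ with
$J^0(\mu)<\infty$. Take $R$ so large that $\mu\in\PPP_R$ and the cost of
leaving $\PPP_R$ exceeds $J^0(\mu)+1$. For each neighborhood $O$ of $\mu$
we then have $P(L(Z)\in O\cap\PPP_R)\geq e^{-s_n(J^0(\mu)+o(1))}$. If $O$
is small and $n$ is large, $F-f_n$ is close to $F(\mu)-\FFF_\kappa(\mu)$ on
this event.

The last assertion is the case $F=0$, since $\omega_\kappa\leq1$. \qed

\medskip
It remains to remove the weight $\omega_\kappa$, which is small only if
$K$ is badly conditioned. We do so by perturbing the pivots.

\begin{Lemma}\label{Lemma:Singular}
Let $G$ be an $n$-by-$n$ Gaussian matrix of variance $1/n$. For every
deterministic $A$ and every $\eta>0$ we have
$E\tau(|A+\sqrt\eta G|^{-1/4})\leq C\eta^{-1/8}$, with $C$ absolute.
\end{Lemma}
\proof Let $\sigma_1\leq\dots\leq\sigma_n$ be the singular values of
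$A+\sqrt\eta G$. Delete $k-1$ rows. Let $\delta_j$ be the distance from
the $j^{th}$ remaining row to the span of the other remaining rows. Then
$\delta_j^2$ is stochastically at least $\eta\chi^2_{\beta k}/\beta n$. By
the negative second moment identity \cite[Lemma A.4]{TV}, the sum of the
inverse squares of the $n-k+1$ singular values of the smaller matrix is
$\sum_j\delta_j^{-2}$. By interlacing,
$k\sigma_{2k-1}^{-2}\leq\sum_j\delta_j^{-2}$ for $2k-1\leq n$.

For $k\geq3$ this gives $E\sigma_{2k-1}^{-2}\leq3n^2/\eta k^2$. Hence
$E\sigma_i^{-1/4}\leq C\eta^{-1/8}(n/i)^{1/4}$ for $i\geq5$. For $k=1$ it
gives $\sigma_1^{-1/2}\leq\sum_j\delta_j^{-1/2}$, so that
$E\sigma_1^{-1/4}\leq C\eta^{-1/8}n^{5/8}$. Now sum over $i$. \qed

\subsection{End of the proof}
Fix a bounded Lipschitz $F$. Let $\mathcal E$ be the event
$\tau(S^2)+\tau(TT^*)\leq R$. By (\ref{eq:tight}) and its analogue for
$T$, we can choose $R$ so that for large $n$ both $P(\mathcal E)\geq3/4$
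and
$$E[e^{s_nF(L(S))}\mathbf 1_{\mathcal E}]\geq\tfrac12Ee^{s_nF(L(S))}.$$
Let $(T',S')$ be an independent copy of $(T,S)$. For $0<\eta<1$, the pair
$$(T^\eta,S^\eta)=\sqrt{1-\eta}\,(T,S)+\sqrt\eta\,(T',S')$$
has the same law as $(T,S)$. Condition on a value of $(T,S)$ in
$\mathcal E$. By Lemma~\ref{Lemma:Singular} and Markov's inequality, with
probability at least $1/2$ the pair $(T',S')$ lies in $\mathcal E$ and all
the pivots of $(T^\eta,S^\eta)$ satisfy $\tau(|Q_j|^{-1/4})\leq C_\eta$.
Suppose that this happens. Then $d(L(S^\eta),L(S))\leq2\sqrt{\eta R}$.

Put $K=K(T^\eta,S^\eta)$. By Lemma~\ref{Lemma:Pivots} and back
substitution, each block of $K^{-1}$ is a polynomial in the blocks of
$T^\eta$ and $S^\eta$ and the inverses of the pivots. These polynomials
depend only on $\ell$ and $w$. We apply H\"older's inequality for Schatten
quasi-norms, together with the subadditivity of $\trace|\cdot|^\alpha$ for
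$\alpha\leq1$. It follows that $\tau(|K^{-1}|^\alpha)\leq C'_\eta$ for some
$\alpha=\alpha(\ell,w)\in(0,1]$, with $C'_\eta$ independent of $n$.

Since $K$ is block triangular, the inverse of its leading principal block
submatrix of any order is the corresponding submatrix of $K^{-1}$. Using
$\log(1+\kappa x^2)\leq C_\alpha\kappa^{\alpha/2}x^\alpha$, we get
$$-\log\omega_\kappa(T^\eta,S^\eta)\leq\frac{\beta nw}{2}
\trace\log(1+\kappa|K^{-1}|^2)\leq C''_\eta\kappa^{\alpha/2}s_n.$$
Altogether, for large $n$,
$$1\geq\frac{E[e^{s_nF(L(S))}\omega_\kappa(T,S)]}{Ee^{s_nF(L(S))}}\geq
\frac14\exp\Bigl(-s_n\bigl(2\|F\|_{\rm Lip}\sqrt{\eta R}
+C''_\eta\kappa^{\alpha/2}\bigr)\Bigr).$$
Let $n\to\infty$, then $\kappa\to0$, then $\eta\to0$. In view of
Lemma~\ref{Lemma:Weighted}, the hypothesis of Lemma~\ref{Lemma:Approx}
holds for the functions $J_{\ell,w,\kappa}$ along any sequence
$\kappa\downarrow0$. Exponential tightness follows from (\ref{eq:tight}).
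\qed

\section{Proof of Theorem \ref{Theorem:Main}}\label{sec:proofII}
Put $X=X(N,W)$ and $a=\beta NW/2$. By (\ref{eq:tight}), $L(X)$ is
exponentially tight at speed $a$. Fix a bounded Lipschitz $F$, and for a
random Hermitian matrix $A$ put
$$\Lambda(A)=a^{-1}\log Ee^{aF(L(A))}.$$
Constants $C$ in this section depend only on $F$, and all estimates are
for $N$ large.

\subsection{Proportional bandwidth}\label{subsec:proportional}
Suppose that $\rho<\infty$. We place the band between two staircases of
the same shape and slightly different block sizes.

\subsubsection{}
Fix a large $w$ and put
$$\ell=\lfloor\rho w\rfloor+1,\qquad n_-=\lfloor W/(w+1)\rfloor,\qquad
n_+=\lceil W/w\rceil.$$
Let $S^\pm=\sqrt{n_\pm/W}\,S(\ell,w,n_\pm)$, so that $S^\pm$ has variance
$1/W$. The ratios $\ell n_\pm/N$, $wn_\pm/W$ and $\ell ws_{n_\pm}/a$ are all
$1+O(1/w)$. Let
$$I^{(w)}(\mu)=(\ell w)^{-1}J_{\ell,w}(\sqrt w\cdot\mu).$$
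By Theorem~\ref{Theorem:Staircase}, Varadhan's lemma, and the last
inequality in (\ref{eq:metric}),
\begin{equation}\label{eq:pm}
|\Lambda(S^\pm)-\sup(F-I^{(w)})|\leq C/w.
\end{equation}

\subsubsection{}
Let $S_0^-$, $X_0$, $S_0^+$ be the upper left corners of $S^-$, $X$, $S^+$
of size $\min(N,\ell n_-,\ell n_+)$. By (\ref{eq:metric}), passing to the
corner changes $\Lambda$ by at most $C/w$. A staircase pattern with block
size $n$ contains $\{|i-j|\leq wn\}$ and is contained in
$\{|i-j|<(w+1)n\}$. Hence the patterns of $S_0^-$, $X_0$, $S_0^+$ increase
in this order, and differ in $O(W/w)$ positions per row.

It follows that $X_0$ has the law of $S_0^-+\Delta$, where $\Delta$ is
independent of $S_0^-$ and $E\|\Delta\|_2^2=O(1/w)$. With probability at
least $1/2$ we have $\|\Delta\|_2=O(w^{-1/2})$. Restricting to this event
and using (\ref{eq:metric}), we obtain
$$\Lambda(X_0)\geq\Lambda(S_0^-)-Cw^{-1/2}.$$
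In the same way $\Lambda(S_0^+)\geq\Lambda(X_0)-Cw^{-1/2}$. Together with
(\ref{eq:pm}), this gives
$$|\Lambda(X)-\sup(F-I^{(w)})|\leq Cw^{-1/2}.$$
Lemma~\ref{Lemma:Approx} now proves the theorem for $\rho<\infty$.

\subsection{Narrow bands}
Suppose that $N/W\to\infty$. Fix an integer $r\geq2$ and put
$k=\lfloor N/rW\rfloor$, so that $k\to\infty$.

\subsubsection{}
Let $X'$ be the direct sum of the first $k$ consecutive diagonal blocks of
$X$ of size $rW$. These are independent copies of $X(rW,W)$. The matrix
$X'$ differs from the corner of $X$ of size $krW$ by a matrix of rank at
most $2kW$. By (\ref{eq:metric}),
\begin{equation}\label{eq:cut}
|\Lambda(X)-\Lambda(X')|\leq C/r.
\end{equation}

\subsubsection{}
We claim that $L(X')$ satisfies the LDP at speed
$k\beta rW^2/2=(1+o(1))a$ with rate function $\conv I_r$. It is the
average of $k$ independent copies of $L(X(rW,W))$. So by
\S\ref{subsec:proportional} and Varadhan's lemma, for every bounded
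continuous $\varphi$ on $\RR$,
$$a^{-1}\log E\exp\Bigl(a\int\varphi\,dL(X')\Bigr)\longrightarrow
\sup_\nu\Bigl(\int\varphi\,d\nu-I_r(\nu)\Bigr).$$
The Legendre transform of the right side is $\conv I_r$. The upper bound
follows from \cite[Theorem 4.5.3]{DZ} and exponential tightness.

For the lower bound, let $\mu=\sum_j\alpha_j\mu_j$ be a finite convex
combination. Require that for each $j$, a prescribed group of
$(\alpha_j+o(1))k$ blocks have their empirical distributions within
$\epsilon$ of $\mu_j$. The metric $d$ is convex, so this forces
$d(L(X'),\mu)<2\epsilon$. By independence, the probability is at least
$\exp(-a(\sum_j\alpha_jI_r(\mu_j)+o(1)))$. On an open set, the infimum of
$\conv I_r$ equals the infimum of $\sum_j\alpha_jI_r(\mu_j)$ over
combinations lying in that set. The claim is proved.

\subsubsection{}
By the claim, Varadhan's lemma and (\ref{eq:cut}),
$$\limsup_{N\to\infty}|\Lambda(X)-\sup(F-\conv I_r)|\leq C/r.$$
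A last application of Lemma~\ref{Lemma:Approx} completes the proof of
Theorem~\ref{Theorem:Main}. \qed

\section{Concluding remark}
We have treated Gaussian entries whose variance is constant on a band.
The constancy is used in Lemma~\ref{Lemma:Householder}, and the shape of
the band in Lemma~\ref{Lemma:Pivots}. There the exponents $\ell-j$ arise
from a product of Gram determinants, and it is the representation of the
negative powers of these determinants as Gaussian integrals that produces
a plurisubharmonic potential. We have no substitute for this step for the
general variance profiles of \cite{guionnet} and \cite{AZ}, and we make no
claim about them. We also leave open whether $I_\rho$ is convex for
finite $\rho>1$, and whether it agrees with the rate in the upper bound of
\cite{guionnet}.

\end{document}
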